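\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{res}{Result}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cL{\mathcal{L}}
\newcommand\cS{\mathcal{S}}
\newcommand\cG{\mathcal{G}}
\newcommand\ff{\mathfrak{f}}
\newcommand\fd{\mathfrak{d}}
\newcommand\dv{\operatorname{div}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\Step[2]{\medskip\noindent\fbox{\textbf{Step #1}}\ \emph{#2.}\par\smallskip}

\begin{document}

\title[Blow-up for barely supercritical Schr\"odinger systems]
{Finite time blow-up for a log energy-supercritical defocusing Schr\"odinger system with radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A defocusing Schr\"odinger system can blow up when its nonlinearity exceeds the energy-critical one by only a power of a logarithm. For every $n\ge3$ and $\gamma>\frac n{n-2}$ we construct a smooth, positive, gauge-invariant potential $F$ on $\C^{14}$ and a radial Schwartz solution of $i\partial_tu+\triangle u=\nabla F(u)$ in $\R^n$ that becomes unbounded in finite time. The potential has the good sign in the Morawetz identity, it satisfies $|D^sF(z)|\lesssim_s|z|^{\frac{2n}{n-2}-s}\log^\gamma(2+|z|)$ for all $s$, and there is no forcing term. As a consequence, bounds on higher Sobolev norms that hold for all energy-critical defocusing systems cannot be polynomial in the energy. The proof rests on an implosion of several compressible fluids that carries all of its energy to the origin.
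\end{abstract}

\maketitle

\section{Introduction}

This paper is about the system
\begin{equation}\label{Eqn:NLS}
i\partial_tu+\triangle u=\nabla F(u),\qquad u(t,x)\in\C^m,\quad x\in\R^n,\quad n\ge3.
\end{equation}
The gradient is taken with respect to $\ip z{z'}:=\Re\sum z_l\bar z_l'$. Let $2^*:=\frac{2n}{n-2}$ and $0<\varepsilon<2^*-2$. We call a smooth function $F$ on $\C^m$ \emph{$\varepsilon$-defocusing} if $F(0)=0$ and, for $z\neq0$ and $\theta\in\R$,
\begin{equation}\label{Eqn:Defoc}
F(e^{i\theta}z)=F(z)>0,\qquad \ip z{\nabla F(z)}\ge(2^*-\varepsilon)F(z).
\end{equation}
For such an $F$ the mass, the momentum and the energy $\int\frac12|\nabla u|^2+F(u)\,dx$ are conserved, and the energy controls the $\dot H^1$ norm. The potential enters the virial and Morawetz identities through $\ip u{\nabla F(u)}-2F(u)$, which is positive. The model is the scalar equation
\begin{equation}\label{Eqn:Scalar}
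i\partial_tu+\triangle u=|u|^{\frac4{n-2}}u\,g(|u|),\qquad g>0\ \text{nondecreasing}.
\end{equation}

If $g=1$ then scaling preserves the energy, and \eqref{Eqn:Scalar} is energy-critical. Its solutions are global and scatter. For radial data this is due to Bourgain \cite{bourg}, Grillakis \cite{grill} (regularity) and Tao \cite{taorad}; for general data see \cite{ckstt,rv,visan}.

If $g$ is a positive power of $|u|$ then the equation is energy-supercritical. Tao \cite{taosys} showed that for each supercritical power there is a homogeneous defocusing potential on some $\C^m$ for which \eqref{Eqn:NLS}, with a smooth forcing term added, blows up. For the scalar equation, blow-up was proved for certain powers in dimensions $n\ge5$ by Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs}, and in dimensions $3$, $4$, $5$ by Buck, Carballeira, G\'omez-Serrano and Shi \cite{bcgs}. See \cite{oai} for stable blow-up on a torus.

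Between these two regimes lie the barely supercritical equations, for which $g$ is unbounded but grows more slowly than every power. Tao \cite{taowave} proved global regularity for the radial wave equation in $\R^3$ with $g=\log(2+u^2)$; see also \cite{ch}. Roy \cite{roy1,roy2} proved scattering for radial solutions of \eqref{Eqn:Scalar} with $n\in\{3,4,5\}$ when $g$ is a small power of $\log\log(10+|u|^2)$. These results raise a basic question. Does regularity persist throughout the barely supercritical regime, so that blow-up needs a loss of a power? To our knowledge, in every blow-up result in the literature for defocusing Schr\"odinger equations or systems on $\R^n$, the nonlinearity does exceed the critical one by a power. We show that for systems the answer is no: a power of the logarithm is enough.

Recall that Schwartz data give a unique maximal Schwartz solution of \eqref{Eqn:NLS}, which is radial if the data are, and which can be continued as long as it stays bounded (see \cite[Section 1]{taosys}). Our main result is the following.

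\begin{thm}\label{Thm:Main}
Let $n\ge3$, $\gamma>\frac n{n-2}$ and $0<\varepsilon<2^*-2$. There is an $\varepsilon$-defocusing potential $F$ on $\C^{14}$ with
\begin{equation}\label{Eqn:Growth}
\begin{aligned}
|D^sF(z)|&\le C_s|z|^{2^*-s}\log^\gamma(2+|z|)&&(z\ne0,\ s=0,1,2,\dots),\\
F(z)&\ge c\,|z|^{2^*}\log^{\gamma-1}(2+|z|)&&(|z|\ge1),
\end{aligned}
\end{equation}
and a radial Schwartz solution $u$ of \eqref{Eqn:NLS} on an interval $[-\delta,0)$ that blows up at time $0$. More precisely,
\begin{itemize}
\item[(i)] $\|u(t)\|_{L^\infty}\approx\big(|t|\log^{\gamma-\frac12}\frac1{|t|}\big)^{-\frac{n-2}4}$ and $\|D^2u(t)\|_{L^2}\gtrsim|t|^{-\frac14}$ as $t\to0$;
\item[(ii)] $u(t)$ converges in $H^1$ as $t\to0$, and $u\in L_{t,x}^{\frac{2(n+2)}{n-2}}([-\delta,0)\times\R^n)$.
\end{itemize}
\end{thm}

\begin{rem}
If $n=3$ this is blow-up for a nonlinearity of size $|u|^5\log^{3+}(2+|u|)$. The arguments of \cite{bourg,taorad,roy1,roy2} rely on radial symmetry, the conservation laws, the Morawetz inequality, Strichartz estimates, and bounds on the nonlinearity and its derivatives. No argument with only these inputs can reach $g=\log^\gamma$ with $\gamma>\frac n{n-2}$.
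\end{rem}

\begin{rem}
By (ii) the energy does not concentrate and the critical Strichartz norm stays finite. So the blow-up criterion of \cite{roy2}, which is in terms of this norm, does not extend to these systems.
\end{rem}

\begin{rem}
As in \cite{taosys}, the potential is built together with the solution. We do not prove blow-up for the scalar equation \eqref{Eqn:Scalar}, and we do not claim that the numbers $\frac n{n-2}$ and $14$ are optimal.
\end{rem}

The theorem also limits the quantitative theory at the critical power.

\begin{cor}\label{Cor:Crit}
Let $n\ge3$, $0<\nu<\frac2n$ and $0<\varepsilon<2^*-2$. There are constants $C_s$ such that for every large $E$ one can find an $\varepsilon$-defocusing potential $F_E$ on $\C^{14}$ with $|D^sF_E(z)|\le C_s|z|^{2^*-s}$, and a radial Schwartz solution on some interval $[t_1,t_2]$, with energy at most $E$ and
\[
\|u(t_2)\|_{\dot H^2}\ge\exp(E^\nu)\,\|u(t_1)\|_{\dot H^2}>0 .
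\]
\end{cor}

We fix some notation. Write $\cL u:=i\partial_tu+\triangle u$, $r:=|x|$ and $\dv:=\partial_r+\frac{n-1}r$. To a radial function $u$ we attach the fields
\[
\cG(u):=(\rho,j,k,a,b):=\big(|u|^2,\ \ip{iu}{u_r},\ \ip{iu}{u_t},\ |u_r|^2,\ \ip{u_r}{u_t}\big).
\]
A direct computation gives
\begin{equation}\label{Eqn:Ident}
\begin{aligned}
\ip{\cL u}{iu}&=\tfrac12\rho_t+\dv j,&\ip{\cL u}{u_r}&=\tfrac12j_t+\tfrac12(a-k)_r+\tfrac{n-1}ra,\\
\ip{\cL u}{u}&=-k-a+\tfrac12\triangle\rho,&\ip{\cL u}{u_t}&=\dv b-\tfrac12a_t .
\end{aligned}
\end{equation}
If $\Phi(t,r)$ is real, we say that $(u,\Phi)$ is \emph{balanced} if $\ip{\cL u}{iu}=0$ and $\ip{\cL u}{du}=d\Phi$. If $u$ solves \eqref{Eqn:NLS} then $(u,F(u))$ is balanced; these are the local conservation laws. By \eqref{Eqn:Ident}, $(u,\Phi)$ is balanced on a rectangle in $\{r>0\}$ if and only if there are functions $Z,E,\Pi$ such that
\begin{equation}\label{Eqn:Param}
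\begin{gathered}
\rho=\rho[Z]:=r^{1-n}Z_r,\qquad j=j[Z]:=-\tfrac12r^{1-n}Z_t,\qquad a=-\tfrac r{2(n-1)}(j_t+\Pi_r),\\
b=\tfrac12r^{1-n}E_t,\qquad2\Phi=r^{1-n}E_r-a,\qquad k=a-2\Phi-\Pi .
\end{gathered}
\end{equation}
A $\C^d$-valued function $w$ of two real variables is \emph{free} at a point if the nine vectors $w$, $iw$, $\partial_pw$, $i\partial_pw$, $\partial_p\partial_qw$ are linearly independent over $\R$ there. This property is unaffected by a change of variables or by multiplication by a positive function.

Theorem \ref{Thm:Main} is deduced in Section \ref{Sec:Thm} from a statement that is local in space.

\begin{prop}\label{Prop:Local}
Let $n,\gamma,\varepsilon$ be as in Theorem \ref{Thm:Main}. There are an $\frac\varepsilon2$-defocusing potential $F$ on $\C^{14}$ satisfying \eqref{Eqn:Growth}, numbers $t_0,r_0>0$, and a radial solution $u=(u^1,\dots,u^{14})$ of \eqref{Eqn:NLS}, smooth on $\{-t_0\le t\le0,\ r\le r_0\}\setminus\{(0,0)\}$, such that
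\begin{itemize}
\item[(a)] $|u|\to\infty$ as $(t,r)\to(0,0)$, and \textup{(i)}, \textup{(ii)} hold on the ball $r\le r_0$;
\item[(b)] $r\mapsto|u(0,r)|$ is strictly decreasing;
\item[(c)] on the segment $\{0\}\times[\frac{r_0}9,r_0]$ of the $(t,r)$ plane, $u$ is free, $u^{13}\ne0$, and $u^{14}/u^{13}$ is injective with invertible differential.
\end{itemize}
\end{prop}

Here are the ideas behind this proposition, which is proved in Section \ref{Sec:Prop}. We choose $u$ first and $F$ afterwards, a strategy that we take from \cite{taosys}. The solution there is discretely self-similar, so it sheds a fixed fraction of its energy at each scale, and this forces a supercritical power. We need this fraction to tend to zero.

Our solution has a core of radius $e^{-\tau}$ and amplitude $\alpha$, in which the phases have large size $A$. To leading order its components then move as compressible fluids, as the single component does in \cite{mrrs}. We find a self-similar motion of four fluids that leaves cold matter at rest behind it and carries all the energy inwards, like a Sedov blast wave \cite{sedov} run backwards. The core has energy $A^2\alpha^2e^{-(n-2)\tau}$. What it leaves behind is only the gradient energy $\alpha^2e^{-(n-2)\tau}$ per unit of $\tau$, a fraction $A^{-2}$. With $A^2\approx\tau$ the energy of the core can therefore decay like $\tau^{-\kappa}$, with $\kappa>0$ as small as we like. The potential must then have size $\tau^\gamma\alpha^{2^*}$ with $\gamma=\frac{n+2\kappa}{n-2}$.

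The large phases are absorbed by symmetries of $F$, which is why its derivatives lose no further logarithms. The remaining errors are removed exactly with the lemma of Section \ref{Sec:Pert}. The same lemma lets us attach the solution to a Schwartz solution at infinity, without the forcing term needed in \cite{taosys}.

\section{A perturbation lemma}\label{Sec:Pert}

For a $\C^d$-valued function $w$ of $X\in\R^2$ let
\[
\Gamma(w):=\big(|w|^2,\ \ip{iw}{\partial_pw},\ \ip{\partial_pw}{\partial_qw}\big)_{p,q=1,2}.
\]
For $s\ge2$ let $\|\xi\|_s:=\max_{|\nu|\le s-2}\|\partial^\nu\xi\|_{C^{2,1/2}(\R^2)}$, and let $C_b^\infty$ be the space where all these norms are finite. The next lemma is proved by the method of G\"unther \cite{gunther}. An embedding theorem for data of this type is in the appendix of \cite{taosys}.

\begin{lem}\label{Lem:Pert}
Assume either that $\eta\in C_c^\infty(\R^2)$ is real and $w$ is smooth and free near its support, or that $\eta=1$ and $w$ is smooth, free and $2\pi$-periodic in both variables. If $\ff=(\ff_0,\ff_p,\ff_{pq})\in C_b^\infty$ is real, $\ff_{pq}=\ff_{qp}$, and $\|\ff\|_2$ is small enough, then there is $\xi\in C_b^\infty$ such that
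\[
\Gamma(w+\eta^2\xi)=\Gamma(w)+\eta^2\ff,\qquad\|\xi\|_2\lesssim\|\ff\|_2,\qquad\|\xi\|_s\lesssim_s\|\ff\|_s+\|\xi\|_{s-1}^2\quad(s\ge3).
\]
In the periodic case, if $T\in2\pi\Z$ and $\xi^T(X):=\xi(X_1+T,X_2)-\xi(X)$, then also $\|\langle X_1\rangle\xi^T\|_2\lesssim\|\langle X_1\rangle\ff^T\|_2$.
\end{lem}

\begin{proof}
Let $\mathcal R:=(1-\triangle)^{-1}$ on $\R^2$; it maps $C^{0,1/2}$ to $C^{2,1/2}$. Call an expression \emph{tame} if it is a finite sum of terms $c\,\mathcal R(Q)$, where $c\in C_b^\infty$ and $Q$ is a constant coefficient quadratic form in the derivatives of $\xi$ of order at most two. For example $|\xi|^2$ is tame. The third derivatives of $\xi$ cancel in
\begin{gather*}
(1-\triangle)\ip{i\xi}{\partial_p\xi}+\partial_p\ip{i\xi}{\triangle\xi},\\
(1-\triangle)\ip{\partial_p\xi}{\partial_q\xi}+\partial_p\ip{\triangle\xi}{\partial_q\xi}+\partial_q\ip{\triangle\xi}{\partial_p\xi}.
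\end{gather*}
Put $V:=\eta^2\xi$. Then $\ip{iV}{\partial_pV}=\eta^4\ip{i\xi}{\partial_p\xi}$ and
\[
\ip{\partial_pV}{\partial_qV}=\eta^4\ip{\partial_p\xi}{\partial_q\xi}+\eta^3\big(\partial_p\eta\,\partial_q|\xi|^2+\partial_q\eta\,\partial_p|\xi|^2\big)+4\eta^2\partial_p\eta\,\partial_q\eta\,|\xi|^2 .
\]
Hence there are tame $P,P_p,Q_p,Q_{pq}=Q_{qp}$ with
\[
\ip{iV}{\partial_pV}=\partial_p(\eta^2P)+\eta^2Q_p,\qquad
\ip{\partial_pV}{\partial_qV}=\partial_p(\eta^2P_q)+\partial_q(\eta^2P_p)+\eta^2Q_{pq}.
\]
The part of $\Gamma(w+V)$ that is linear in $V$ is
\[
\big(2\ip wV,\ \ \partial_p\ip{iw}V-2\ip{i\partial_pw}V,\ \ \partial_p\ip{\partial_qw}V+\partial_q\ip{\partial_pw}V-2\ip{\partial_p\partial_qw}V\big).
\]
So it is enough to have, on the support of $\eta$,
\begin{gather*}
2\ip w\xi=\ff_0-\eta^2|\xi|^2,\qquad\ip{iw}\xi=-P,\qquad\ip{\partial_pw}\xi=-P_p,\\
2\ip{i\partial_pw}\xi=Q_p-\ff_p,\qquad2\ip{\partial_p\partial_qw}\xi=Q_{pq}-\ff_{pq}.
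\end{gather*}
The nine vectors have a dual family that extends to $C_b^\infty$ functions, periodic in the second case. Expanding $\xi$ in this family gives an equation $\xi=\mathcal A\ff+\mathcal B(\xi,\xi)$. Here $\mathcal A$ is multiplication by a $C_b^\infty$ matrix, and $\mathcal B$ is symmetric, bilinear and bounded on $C^{2,1/2}$. We solve it by contraction. Since $\mathcal R$ commutes with derivatives, the Leibniz rule gives
\[
\|\mathcal B(\xi,\xi)\|_s\le C\|\xi\|_2\|\xi\|_s+C_s\|\xi\|_{s-1}^2
\]
with $C$ independent of $s$. By induction on $s$ the iterates are bounded in every norm, and the estimates follow.

In the periodic case $\xi^T=\mathcal A\ff^T+\mathcal B(2\xi+\xi^T,\xi^T)$. The kernel of $\mathcal R$ decays exponentially. Together with interior Schauder estimates, this shows that $\mathcal R$ maps $C^{0,1/2}$ to $C^{2,1/2}$ also with the weight $\langle X_1\rangle$. So the Neumann series of this linear equation for $\xi^T$ converges in the weighted norm.
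\end{proof}

We also record two elementary facts. First, for $z\ne0$ the matrix
\begin{equation}\label{Eqn:Herm}
\mathsf H(\pi,z):=\frac{\pi z^*+z\pi^*}{|z|^2}-\frac{\ip\pi z\,zz^*}{|z|^4}
\end{equation}
is Hermitian, and $\mathsf H(\pi,z)z=\pi$ whenever $\ip\pi{iz}=0$. The second fact produces a potential with a given gradient along $u$.

\begin{lem}\label{Lem:Env}
Let $u,\pi,\Phi$ be smooth functions of $X$ with $\ip\pi{du}=d\Phi$. Let $G(X,z)$ and $X(z)$ be smooth, with $G(X,u(X))=\Phi(X)$, $\nabla_zG(X,u(X))=\pi(X)$ and $X(u(X))=X$. Then $z\mapsto G(X(z),z)$ has gradient $\pi(X)$ at $z=u(X)$.
\end{lem}

\begin{proof}
Differentiating $G(X,u(X))=\Phi(X)$ gives $d_XG=d\Phi-\ip\pi{du}=0$ at $z=u(X)$. Now use the chain rule.
\end{proof}

\section{Proofs of Theorem \ref{Thm:Main} and Corollary \ref{Cor:Crit}}\label{Sec:Thm}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Let $F,u$ be given by Proposition \ref{Prop:Local}, and let $R:=r_0/9$. We call a function \emph{flat} if it vanishes to infinite order on $t=0$.

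\emph{The outer solution.} Multiply $u(0)$ by a radial cutoff with values in $[0,1]$, equal to $1$ on $[R,8R]$ and supported in $(\frac R2,9R)$. Let $u^{\rm out}$ be the Schwartz solution near $t=0$ with these data. The equation determines all time derivatives at $t=0$, so $u-u^{\rm out}$ is flat for $R\le r\le8R$. On this annulus extend $u$ smoothly to small $t>0$. Let $\chi(r)$ be smooth, equal to $0$ for $r\le4R$ and to $1$ for $r\ge5R$, and put $\tilde u:=(1-\chi)u+\chi u^{\rm out}$.

\emph{Restoring the conservation laws.} On a rectangle $[-t_1,0]\times[R,8R]$ choose triples $(Z,E,\Pi)$ as in \eqref{Eqn:Param} for $(u,F(u))$ and for $(u^{\rm out},F(u^{\rm out}))$, with $Z=E=0$ at $(0,R)$. Their difference is flat. Combine them with the weights $1-\chi$ and $\chi$, and let $\cG'$ and $\Phi'$ be the fields that \eqref{Eqn:Param} associates with the combination. Then $\cG'-\cG(\tilde u)$ and $\Phi'-F(\tilde u)$ are flat and vanish unless $4R\le r\le5R$. We extend both by zero to $t>0$.

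Let $\ff$ be $\cG'-\cG(\tilde u)$, completed with a zero $tt$ entry, and multiplied by a cutoff in $t/\delta$ that equals $1$ for $|t|\le\delta$. By flatness $\|\ff\|_s=O(\delta^\infty)$ for every $s$. By (c) there is a cutoff $\eta$, independent of $\delta$, equal to $1$ near $\{0\}\times[4R,5R]$ and supported in $3R<r<6R$, such that $\tilde u$ is free near its support. Lemma \ref{Lem:Pert} gives $u':=\tilde u+\eta^2\xi$ with $\|\xi\|_s=O(\delta^\infty)$, such that $(u',\Phi')$ is balanced for $-\delta\le t\le0$. For these times $u'=u$ if $r\le3R$ and $u'=u^{\rm out}$ if $r\ge6R$.

\emph{Correcting the potential.} Put $\Phi^\sharp:=\Phi'-F(u')$ and $\pi^\sharp:=\cL u'-\nabla F(u')$. On $[-2\delta,2\delta]\times[R,8R]$ they are $O(\delta^\infty)$ with all derivatives. For $-\delta\le t\le0$ they vanish unless $3R\le r\le6R$, and they satisfy $\ip{\pi^\sharp}{iu'}=0$ and $\ip{\pi^\sharp}{du'}=d\Phi^\sharp$. We multiply both by a cutoff equal to $1$ on $[-\delta,\delta]\times[3R,6R]$ and supported in $(-2\delta,2\delta)\times(2R,7R)$. The bounds persist.

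By (c), for small $\delta$ the ratio of the last two components of $u'$ embeds a fixed rectangle $[-t_2,t_2]\times[R,8R]$ into $\C$, with uniformly smooth inverse. Let $X(z)$ be this inverse evaluated at $z_{14}/z_{13}$. By (b) and (c) there is a gauge-invariant $\chi^\sharp\in C_c^\infty(\C^{14})$, independent of $\delta$, that equals $1$ near $\{u(0,r):3R\le r\le6R\}$ and is supported in
\[
\{z:\ z_{13}\ne0,\ \ |u(0,7R)|<|z|<|u(0,2R)|\}.
\]
With $H^\sharp:=\mathsf H(\pi^\sharp,u')$ and $X=X(z)$, define
\[
F^\sharp(z):=\chi^\sharp(z)\Big[\Phi^\sharp(X)+\tfrac12\ip{H^\sharp(X)z}z-\tfrac12\ip{H^\sharp(X)u'(X)}{u'(X)}\Big],
\]
and let $F^\sharp:=0$ where $X(z)$ is undefined. This function is smooth and gauge-invariant.

Let $\delta$ be small and $-\delta\le t<0$. By (a), (b) and continuity, $|u'|>|u(0,2R)|$ for $r\le R$ and $|u'|<|u(0,7R)|$ for $r\ge8R$. So $\nabla F^\sharp(u')=0$ in these regions. For $R\le r\le8R$, Lemma \ref{Lem:Env} shows that the bracket has value $\Phi^\sharp$ and gradient $\pi^\sharp$ at $u'$. Where these do not both vanish, $\chi^\sharp=1$ near $u'$. Hence $\cL u'=\nabla(F+F^\sharp)(u')$ on $[-\delta,0)\times\R^n$.

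Finally, $F^\sharp$ is supported in a fixed compact subset of $\C^{14}\setminus\{0\}$ and tends to $0$ in $C^1$ as $\delta\to0$. So $F+F^\sharp$ is $\varepsilon$-defocusing and satisfies \eqref{Eqn:Growth} for small $\delta$. Properties (i) and (ii) for $u'$ follow from (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Crit}]
Take $\gamma>\frac n{n-2}$ with $\nu\gamma(n-2)<2$, and take $F,u$ from Theorem \ref{Thm:Main}. Let $t_1:=-\delta$ and $t_2:=-e^{-\tau}$ with $\tau$ large. By (i), $|u|\le B:=e^{C\tau}$ on $[t_1,t_2]$. Fix a smooth concave function $\omega$ with $\omega(s)=s$ for $s\le1$ and $\omega$ constant for $s\ge2$. Put $\omega_B(z):=B\omega(|z|/B)$ and
\[
\tilde F(z):=\big(|z|/\omega_B(z)\big)^{2^*}F\big(\omega_B(z)\,z/|z|\big).
\]
Then $\tilde F=F$ for $|z|\le B$, and $|D^s\tilde F|\lesssim_s\tau^\gamma|z|^{2^*-s}$. Since $0\le s\omega'/\omega\le1$, $\tilde F$ is $\varepsilon$-defocusing. Let $\Lambda:=\tau^{\gamma(n-2)/4}$. The function $\Lambda u$ solves \eqref{Eqn:NLS} with the potential $F_E(z):=\Lambda^2\tilde F(z/\Lambda)$, which obeys the required bounds. Its energy is a fixed multiple of $\tau^{\gamma(n-2)/2}$, and we choose $\tau$ to make this equal to $E$. By (i) its $\dot H^2$ norm grows by a factor $\gtrsim e^{\tau/4}$, which exceeds $\exp(E^\nu)$ for large $E$.
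\end{proof}

\section{Proof of Proposition \ref{Prop:Local}}\label{Sec:Prop}

The core of the solution is described by the following lemma, proved in Subsection \ref{Subsec:Prof}. There are four fluids, labelled $0,+,-,2$. The first three exchange mass, and the label $1$ refers to their total. In the lemma, \emph{smooth} means smooth as a function of $y^2\in[0,\infty)$.

\begin{lem}\label{Lem:Prof}
There are $y_1\in(0,1)$ and smooth positive functions $\varrho_\ell,\nu_\ell$ $(\ell=1,2)$ such that, with $v_\ell:=y\nu_\ell$ and $\mathsf z_\ell(y):=\int_0^y\varrho_\ell(s)s^{n-1}ds$,
\begin{equation}\label{Eqn:Cont}
y^{n-1}\varrho_\ell v_\ell=2\mathsf z_\ell,\qquad\text{and}\qquad\mathsf z_\ell=y^2,\ \ \nu_\ell=1\quad\text{for }y\ge1,
\end{equation}
and such that the following holds. Let $y_1<y_3<1$, and let $\mathsf m$ be smooth with $0\le\mathsf m<\varrho_1$ and $\mathsf m>0$ on $[0,y_3)$. For every large $\mu$ there is a smooth $\mathsf p$, vanishing for $y\ge y_1$, such that $\mathsf q:=\mathsf p+\frac1ny\mathsf p'$ satisfies $|\mathsf q|<\mu\mathsf m$ on $[0,y_3)$ and \eqref{Eqn:Prof} below holds. Put $\varrho_0:=\varrho_1-\mathsf m$, $\varrho_\pm:=\frac12(\mathsf m\pm\mathsf q/\mu)$ and $v_\pm:=v_0\pm\omega$, where $\omega=0$ for $y\ge y_1$ and
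\begin{equation}\label{Eqn:Vel}
\varrho_1v_0+\frac{\mathsf q}\mu\,\omega=\varrho_1v_1,\qquad\frac{\mathsf q}\mu\,v_0+\mathsf m\,\omega=\frac{2y\mathsf p}{n\mu}.
\end{equation}
With sums over $\ell\in\{0,+,-,2\}$, put
\[
\mathsf j:=\sum\varrho_\ell(v_\ell-y),\qquad\mathsf a:=\sum\varrho_\ell(v_\ell-y)^2,\qquad\mathsf f:=\mathsf a+\mathsf q-\tfrac2n\mathsf p .
\]
Then
\begin{equation}\label{Eqn:Prof}
(n-2)y\mathsf j+(n-1)\mathsf a+\tfrac1ny\mathsf p'=0,\qquad\text{and}\qquad\mathsf f>0\ \text{ on }[0,1).
\end{equation}
\end{lem}

The functions $\mathsf j,\mathsf a,\mathsf f$ vanish for $y\ge1$. The identity in \eqref{Eqn:Prof} gives
\begin{equation}\label{Eqn:Hom}
\mathsf f=(n-2)\big(\tfrac1n\mathsf p-y\mathsf j-\mathsf a\big),\qquad\mathsf q-2y\mathsf j-\mathsf a=\tfrac n{n-2}\,\mathsf f .
\end{equation}

\Step1{Constants and coordinates}
We use the variable $\zeta:=\frac{y^2}{1+y^2}\in[0,1]$, so that $y=1$ corresponds to $\zeta=\frac12$. Let $\zeta_1<\zeta_3<\frac12$ correspond to $y_1<y_3$. Fix a smooth function $\beta(\zeta)$ that is positive for $\zeta<\zeta_3$, equals $\exp(-\frac1{\zeta_3-\zeta})$ just to the left of $\zeta_3$, vanishes for $\zeta\ge\zeta_3$, and satisfies $\mathsf m:=(1-\zeta)^{\frac{n-2}2}\beta^2<\varrho_1$. Fix $\mu$ and $\mathsf p$ as in Lemma \ref{Lem:Prof}. Put
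\[
\kappa:=\frac{(n-2)\gamma-n}2>0,\qquad\mathsf e(y):=\frac14\int_0^y(\mathsf a+\mathsf f)(s)s^{n-1}ds .
\]
Fix $K$ so large that $c_0:=\frac12\kappa K\mathsf e(1)>(n-2)^2$, and let $c_1:=\frac{4(n-1)}{n-2}c_0$.

For $t\le0$ and $(t,r)\ne(0,0)$ near the origin, define $X=(\tau,\zeta)$ by
\[
r^2=e^{-2\tau}\zeta,\qquad-2At=L^2:=e^{-2\tau}(1-\zeta),\qquad A:=\sqrt{K\tau}.
\]
Then $r=Ly$, the pair $X$ is a smooth function of $(t,r^2)$, and $\tau\to\infty$ at the origin. Throughout, $\tau$ is as large as needed. We write
\[
h:=\tau^{-1},\qquad\alpha^2:=e^{(n-2)\tau}\tau^{-1-\kappa},\qquad N:=A^2e^{2\tau}\alpha^2=K\tau^\gamma\alpha^{2^*}.
\]
With $D:=2+\frac h2(1-\zeta)$, differentiation gives
\begin{equation}\label{Eqn:Fields}
\partial_r=re^{2\tau}Y_1,\quad\partial_t=Ae^{2\tau}Y_2,\qquad Y_2:=\tfrac2D(\partial_\tau+2\zeta\partial_\zeta),\quad Y_1:=2\partial_\zeta-Y_2 .
\end{equation}

Let $\cS$ be the set of functions of $(\zeta,h)$ that are smooth on $[0,1]\times[0,h_0]$ for some $h_0>0$. The fields $Y_1,Y_2$ preserve each class $e^{c\tau}\tau^{c'}\cS$. We write $f\simeq g$ for two elements of a class if their coefficients in $\cS$ agree at $h=0$; then $f-g$ lies in $h$ times the class. By \eqref{Eqn:Fields}, to differentiate up to $\simeq$ we may treat powers of $\tau$ as constants, and $L$ as a function of $t$ alone with $\dot L=-A/L$.

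Fix $\lambda$ such that $\lambda-\tau$ is a smooth function of $\zeta\in[0,1]$ and $\lambda=\log\frac1r$ for $\zeta\ge\frac14$. Fix a smooth $\chi(\zeta)$ equal to $0$ for $\zeta\le\frac14$ and to $1$ for $\zeta\ge\frac12$.

\Step2{The four fluids}
Define
\[
Z_\ell:=\frac{L^2\mathsf z_\ell(y)}{\lambda^{1+\kappa}}\ \ (\ell=1,2),\qquad Z_3:=-\frac{c_1\chi\,t^2}{r^2\lambda^{1+\kappa}},\qquad Z_4:=\frac{L^2y^n\mathsf p(y)}{n\mu\,\lambda^{1+\kappa}} .
\]
They lie in $r^n\alpha^2\cS$, and $Z_3\in hr^n\alpha^2\cS$. For $\zeta\ge\frac12$ we have $Z_1=Z_2=r^2\lambda^{-1-\kappa}$, which does not depend on $t$. The densities are
\begin{gather*}
\rho_1:=\rho[Z_1],\qquad\rho_2:=\rho[Z_2+Z_3],\\
\rho_0:=\rho_1-\alpha^2\beta^2,\qquad\rho_\pm:=\tfrac12\big(\alpha^2\beta^2\pm\rho[Z_4]\big).
\end{gather*}
They satisfy $\rho_\ell\simeq\tau^{-1-\kappa}L^{2-n}\varrho_\ell$. Moreover $\rho_0,\rho_2\approx\alpha^2$, and $\rho_\pm>0$ for $\zeta<\zeta_3$. All the $\sqrt{\rho_\ell}$ lie in $\alpha\cS$, because $\sqrt{\rho_\pm}=\alpha\beta/\sqrt2$ for $\zeta\ge\zeta_1$.

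We define phases $\phi_0$, $\phi_2$ and $\phi_\pm:=\phi_0\pm\theta$ by
\begin{equation}\label{Eqn:Phase}
\begin{gathered}
\rho_1\partial_r\phi_0+\rho[Z_4]\partial_r\theta=j[Z_1],\qquad\rho[Z_4]\partial_r\phi_0+\alpha^2\beta^2\partial_r\theta=j[Z_4],\\
\rho_2\partial_r\phi_2=j[Z_2],
\end{gathered}
\end{equation}
with $\phi_0=\phi_2=0$ for $\zeta\ge\frac12$ and $\theta=\Theta(t)$ for $\zeta\ge\zeta_1$. Here $\Theta'(t):=-\frac\mu4K\tau_*e^{2\tau_*}$, where $\tau_*(t)$ is the value of $\tau$ at $(t,0)$. The phases $\phi_\pm$ are used only for $\zeta\le\frac12$.

In this range $\tau_*-\tau$ is smooth in $(\zeta,h)$ by the implicit function theorem, and $\Theta'\simeq-\frac\mu4A^2L^{-2}$. Also $Y_1$ is a smooth vector field in $(\zeta,h)$, tangent to $h=0$, with $Y_1\zeta\ge1$. The equations \eqref{Eqn:Phase} say that $Y_1\phi_0$, $Y_1\phi_2$, $Y_1\theta$ are given elements of $A\cS$. Integrating along $Y_1$ we get $\phi_0,\phi_2,\theta-\Theta\in A\cS$. Let $\mu_0=\mu_2:=0$ and $\mu_\pm:=\pm\mu$. Comparing \eqref{Eqn:Phase} with \eqref{Eqn:Cont} and \eqref{Eqn:Vel}, we find
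\begin{equation}\label{Eqn:PhaseLead}
\partial_r\phi_\ell\simeq\frac A{2L}(v_\ell-y),\qquad\partial_t\phi_\ell\simeq\frac{A^2}{4L^2}\big(2y(v_\ell-y)-\mu_\ell\big).
\end{equation}

Let $u_\ell:=\sqrt{\rho_\ell}\,e^{i\phi_\ell}$ and $(\rho^\circ,j^\circ,k^\circ,a^\circ,b^\circ):=\cG(u_0,u_+,u_-,u_2)$. Then $\rho^\circ=\rho[Z_1+Z_2+Z_3]$ and $j^\circ=j[Z_1+Z_2]$ exactly. We have
\begin{equation}\label{Eqn:Classes}
j^\circ\in rA^{-1}N\cS,\qquad k^\circ\in N\cS,\qquad a^\circ\in r^2e^{2\tau}N\cS,\qquad b^\circ\in rAe^{2\tau}N\cS .
\end{equation}
Derivatives of the amplitudes contribute only $h$ times these classes. So, with $\bar N:=K\tau^{-\kappa}L^{-n}$, \eqref{Eqn:PhaseLead} gives
\begin{equation}\label{Eqn:Lead}
j^\circ\simeq\frac{\bar NL}{2A}\,\mathsf j,\quad k^\circ\simeq\frac{\bar N}4(2y\mathsf j-\mathsf q),\quad a^\circ\simeq\frac{\bar N}4\,\mathsf a,\quad b^\circ\simeq\frac{\bar NA}{8L}\,y(\mathsf a+\mathsf f).
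\end{equation}
For the last formula we used $\sum\mu_\ell\varrho_\ell=\mathsf q$ and $\sum\mu_\ell\varrho_\ell v_\ell=\frac2ny\mathsf p$.

\Step3{Exact solutions of the conservation laws}
Fix a smooth function $\mathsf w$ of $y^2$ with $\mathsf w=0$ for $y\ge1$ and $\mathsf w'(y)/y<0$ on $[0,1)$. Let $K'$ be a large constant, chosen in Step 4. Put
\begin{gather*}
Z:=Z_1+Z_2+Z_3,\qquad E:=K\lambda^{-\kappa}\mathsf e(y),\\
\Pi:=\frac K{2\lambda^\kappa L^n}\Big(\frac{\mathsf p}n-y\mathsf j\Big)+\frac1{\lambda^{1+\kappa}}\Big(\frac{c_1\chi}{2r^n}+\frac{K'\mathsf w(y)}{L^n}\Big).
\end{gather*}
Let $(\rho^*,j^*,k^*,a^*,b^*)$ and $\Phi$ be given by \eqref{Eqn:Param}, and let
\[
\fd:=-k^*-a^*+\tfrac12\triangle\rho^*-2^*\Phi .
\]
Thus $\rho^*=\rho^\circ$ and $j^*-j^\circ=j[Z_3]$. Since $E\in r^nN\cS$ and $\Pi\in N\cS$, the starred fields lie in the classes \eqref{Eqn:Classes}, and $\Phi,\fd\in N\cS$. Let $f_0(\zeta):=\frac18(1-\zeta)^{-n/2}\,\mathsf f$. It is positive for $\zeta<\frac12$ and zero for $\zeta\ge\frac12$. Put $\sigma:=f_0+h$.

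\begin{res}\label{Res:Exact}
We have $j^*\simeq j^\circ$, $k^*\simeq k^\circ$, $a^*\simeq a^\circ$, $b^*\simeq b^\circ$ and $\Phi\simeq Nf_0$. Moreover, uniformly in $\zeta$ as $\tau\to\infty$,
\[
\Phi\approx N\sigma,\qquad\fd=o(N\sigma).
\]
\end{res}

\begin{proof}
The terms containing $c_1$ or $K'$ carry an extra factor $h$. Hence
\[
\partial_tj^*\simeq\frac{\bar N}{2L}\big((n-1)\mathsf j+y\mathsf j'\big),\qquad\partial_r\Pi\simeq\frac{\bar N}{2L}\Big(\frac{\mathsf p'}n-\mathsf j-y\mathsf j'\Big),
\]
and \eqref{Eqn:Prof} gives $a^*\simeq\frac14\bar N\mathsf a$. Next $r^{1-n}E_r\simeq\frac14\bar N(\mathsf a+\mathsf f)$ and $E_t\simeq AL^{-2}rE_r$. This gives $\Phi\simeq\frac18\bar N\mathsf f=Nf_0$ and $b^*\simeq b^\circ$. Then
\[
k^*\simeq\tfrac14\bar N\big(\mathsf a-\mathsf f-\tfrac2n\mathsf p+2y\mathsf j\big)\simeq k^\circ .
\]
By \eqref{Eqn:Hom}, and since $\triangle\rho^*\in hN\cS$, we get $\fd\in hN\cS$.

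For $\zeta\ge\frac12$ we need the next order. There $E=K\mathsf e(1)\lambda^{-\kappa}$ and $j^*=c_1t\,r^{-n-1}\lambda^{-1-\kappa}$, with $\lambda=\log\frac1r$, and $\rho_1\simeq\rho_2\simeq2\lambda^{-1-\kappa}r^{2-n}$. In units of $\lambda^{-1-\kappa}r^{-n}\approx hN$, and up to errors $O(h)$, we find
\begin{equation}\label{Eqn:Ext}
\Pi=\tfrac{c_1}2,\quad a^*=c_0,\quad2\Phi=c_0,\quad k^*=-\tfrac{c_1}2,\quad\triangle\rho^*=0,\quad a^\circ=(n-2)^2 .
\end{equation}
In the same sense $\fd=\frac{c_1}2-c_0-\frac n{n-2}c_0=0$.

So $\Phi=N(f_0+hf_1)$ and $\fd=Nhf_2$ with $f_1,f_2\in\cS$, where $f_1>0$ and $f_2=0$ on $\{h=0,\ \zeta\ge\frac12\}$. By continuity $f_1$ is positive and $f_2$ is small near this set. On the rest of $[0,1]$ the function $f_0$ is bounded below. The last two claims follow.
\end{proof}

\Step4{The corrector}
We replace $u_2$ by $U:=u_2w$, where $w(X)\in\C^{11}$ and $|w|=1$, and we set
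\[
u:=(u_0,u_+,u_-,U)\in\C^{14}.
\]
By the product rule, $\cG(u)=(\rho^*,j^*,k^*,a^*,b^*)$ if
\begin{gather*}
\ip{iw}{w_r}=\varpi_r:=\frac{j^*-j^\circ}{\rho_2},\qquad\ip{iw}{w_t}=\varpi_t:=\frac{k^*-k^\circ}{\rho_2},\\
|w_r|^2=\frac{a^*-a^\circ}{\rho_2}-2\varpi_r\partial_r\phi_2,\qquad\ip{w_r}{w_t}=\frac{b^*-b^\circ}{\rho_2}-\varpi_t\partial_r\phi_2-\varpi_r\partial_t\phi_2 .
\end{gather*}
By \eqref{Eqn:Fields}, \eqref{Eqn:Classes} and Result \ref{Res:Exact}, these conditions take the form
\begin{equation}\label{Eqn:Target}
\ip{iw}{dw}=\varpi,\qquad|Y_1w|^2=G_{11},\qquad\ip{Y_1w}{Y_2w}=G_{12},
\end{equation}
where $\varpi(Y_1),\varpi(Y_2)\in A^{-1}\cS$ and $G_{11},G_{12}\in\cS$.

At $h=0$, \eqref{Eqn:Ext} and $c_0>(n-2)^2$ show that $G_{11}>0$ for $\zeta\ge\frac12$. The term $K'\mathsf w$ adds to $G_{11}$ the product of $K'$ with a function that is positive for $\zeta<\frac12$ and zero for $\zeta\ge\frac12$. So we can fix $K'$ such that $G_{11}>0$ on $[0,1]$ at $h=0$. With $G_{22}$ a large constant, the $G_{pq}$ are then the entries, in the frame $Y_1,Y_2$, of a Riemannian metric $G$ on the half-strip. We have $G=G^0+O(h)$, where the coefficients of the metric $G^0$ depend only on $\zeta$.

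Let $e(s):=(\cos s,\sin s)$, and for a small $\epsilon>0$ let
\[
w_\flat:=\big(\sqrt{1-3\epsilon^2},\ \epsilon e(\tau),\ \epsilon e(\zeta),\ \epsilon e(\tau+\zeta)\big)\in\R^7\subset\C^7 .
\]
The six real vectors $w_\flat$, $\partial_pw_\flat$, $\partial_p\partial_qw_\flat$ are independent, so $w_\flat$ is free. Completing the square, we write
\[
G^0-\epsilon^2\big(d\tau^2+d\zeta^2+(d\tau+d\zeta)^2\big)=\beta_1^2\,\big(d\tau+d\psi\big)^2+\beta_2^2\,d\zeta^2
\]
with smooth functions $\beta_1,\beta_2,\psi$ of $\zeta$. Since $\rho^*\approx\alpha^2$, we can fix an integer $M\ge1$ such that, for $T:=2\pi M$ and all large $\tau$,
\begin{equation}\label{Eqn:Period}
\alpha(\tau-\tfrac T4)^2<\rho^*(\tau,\zeta)<\alpha(\tau+\tfrac T4)^2 .
\end{equation}
For a large integer $\Omega$ let
\[
w_\sharp:=\Omega^{-1}\big(\beta_1e^{i\Omega(\tau+\psi)},\ \beta_2e^{i\Omega\zeta},\ 1,\ e^{\zeta+i\tau/M}\big)\in\C^4 .
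\]
The first two entries are Nash twists \cite{nash}. The last two will let us recover $X$ from $u$. The difference $\ff:=(1,\varpi,G)-\Gamma(w_\flat)-\Gamma(w_\sharp)$ has the form
\[
\Omega^{-1}\ff^{(1)}(\zeta)+\Omega^{-2}\ff^{(2)}(\zeta)+\sqrt h\,\ff^{(3)}(\zeta,\sqrt h),
\]
with smooth $\ff^{(l)}$ independent of $\Omega$. Extend these to compactly supported functions of $\zeta\in\R$, and multiply $\ff$ by a cutoff in $\tau$ that vanishes for $\tau\le\tau_0$ and equals $1$ for $\tau\ge\tau_0+1$. For $\Omega$ and $\tau_0$ large, Lemma \ref{Lem:Pert} applies to $w_\flat$ with $\eta=1$. It gives $\xi$ so small that $w_\flat+\xi$ is free, and $w:=(w_\flat+\xi,w_\sharp)$ satisfies $|w|=1$ and \eqref{Eqn:Target}. Since $\ff^T=O(h)$ with all derivatives, we have proved the following.

\begin{res}\label{Res:Corr}
For large $\tau$, $u$ is a smooth radial function, $(u,\Phi)$ is balanced, and $\ip{\cL u}u=2^*\Phi+\fd$. All derivatives of $w$ in $X$ are bounded, and $w(\tau+T,\zeta)-w(\tau,\zeta)$ is $O(h)$ with its derivatives of order at most two.
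\end{res}

\Step5{Expressing $\cL u$ through invariants}
The phases oscillate rapidly, so we describe $u$ by quantities that do not see them. Write $z=(z_0,z_+,z_-,z')\in\C^3\times\C^{11}$ and $\hat z:=z/|z|$. Let $I(z)$ be the list of gauge-invariant polynomials
\[
|z_0|^2,\quad|z_+|^2,\quad|z_-|^2,\quad\Im(z_+z_-\bar z_0^2),\quad\Re(z_p'\bar z_q'),\quad\Im(z_p'\bar z_q'),
\]
and let $J(X):=I(\hat u(X))$.

\begin{res}\label{Res:Force}
There are a real vector $c(X)$ and a Hermitian matrix $H(X)$ with
\begin{equation}\label{Eqn:Force}
\frac{|u|}N\,\cL u=c\cdot\nabla I(\hat u)+H\hat u .
\end{equation}
The functions $c$ and $J$ are bounded with all their derivatives in $X$, and
\[
|c|^2\lesssim\sigma,\qquad|c(\tau+T,\zeta)-c(\tau,\zeta)|+|J(\tau+T,\zeta)-J(\tau,\zeta)|=o(\sqrt\sigma).
\]
The matrix $H$ is supported near $\zeta=\zeta_3$. It is $O(\tau^{-\infty})$ with all its derivatives, and so is $\ip{H\hat u}{\hat u}$.
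\end{res}

\begin{proof}
We have $\phi_++\phi_-=2\phi_0$. So the first three entries of $J$ are in $\cS$, the fourth vanishes, and the others are the real and imaginary parts of $\frac{\rho_2}{\rho^*}w_p\bar w_q$. The claims on $J$ follow from Result \ref{Res:Corr}. Note also that $|u|^2/N\in A^{-2}e^{-2\tau}\cS$.

For $\ell\in\{0,+,-\}$, where $\rho_\ell>0$, we have $\cL u_\ell=(V_\ell+iW_\ell)u_\ell$ with
\[
V_\ell=-\partial_t\phi_\ell-(\partial_r\phi_\ell)^2+\frac{\triangle\sqrt{\rho_\ell}}{\sqrt{\rho_\ell}},\qquad\rho_\ell W_\ell=\tfrac12\partial_t\rho_\ell+\dv(\rho_\ell\partial_r\phi_\ell).
\]
By \eqref{Eqn:Phase}, the densities $\rho_0+\rho_++\rho_-$ and $\rho_+-\rho_-$ satisfy exact continuity equations. Thus $\rho_+W_+=\rho_-W_-=-\frac12\rho_0W_0$. At $u$, the gradient of $\Im(z_+z_-\bar z_0^2)$ is
\[
\rho_0\sqrt{\rho_+\rho_-}\,\big(-2iu_0/\rho_0,\ iu_+/\rho_+,\ iu_-/\rho_-,\ 0\big).
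\]
So the first three components of \eqref{Eqn:Force} hold with $H=0$ if we take
\begin{equation}\label{Eqn:Coeff}
\frac{|u|^2}{2N}\,V_\ell\quad\text{for }|z_\ell|^2,\qquad\frac{|u|^4}{N\rho_0}\sqrt{\frac{\rho_+}{\rho_-}}\,W_+\quad\text{for }\Im(z_+z_-\bar z_0^2).
\end{equation}

Since the total mass is conserved as well, $\ip{\cL U}{iU}=0$. So $\cL U=\mathsf H(\cL U,U)U$, which is the gradient of a linear combination of the remaining invariants. The factor $e^{i\phi_2}$ cancels in $\mathsf H(\cL U,U)$, and
\[
e^{-i\phi_2}\cL U=\Big[-\partial_t\phi_2-(\partial_r\phi_2)^2+i\big(\partial_t+2\partial_r\phi_2\,\partial_r+\triangle\phi_2\big)+\triangle\Big](\sqrt{\rho_2}\,w).
\]
The three groups of terms have sizes $A^2$, $A$, $1$, times $e^{2\tau}\alpha$. The corresponding coefficients $c$, and the coefficient of $|z_0|^2$, are therefore smooth functions of $\zeta$, $\sqrt h$ and the derivatives of $w$ of order at most two.

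The other three coefficients in \eqref{Eqn:Coeff} are defined only for $\zeta<\zeta_3$, and we modify them in two ways. Fix $\zeta_4\in(\zeta_3,\frac12)$. First, we multiply the terms $-\partial_t\phi_\pm-(\partial_r\phi_\pm)^2$ by a cutoff in $\zeta$ equal to $1$ on $[0,\zeta_3]$ and to $0$ on $[\zeta_4,1]$. This changes nothing, since $u_\pm=0$ for $\zeta\ge\zeta_3$.

Second, the contributions of $\triangle\sqrt{\rho_\pm}/\sqrt{\rho_\pm}$ and of $W_+$ have derivatives of order $s$ bounded by $C_sA^{-1}(\zeta_3-\zeta)^{-4-s}$. We multiply them by $\chi_1\big((\zeta_3-\zeta)\log^2\tau\big)$, where $\chi_1=0$ on $(-\infty,1]$ and $\chi_1=1$ on $[2,\infty)$. They become smooth, and tend to zero with all their derivatives as $\tau\to\infty$. This defines $c$.

The error $\pi:=\frac{|u|}N\cL u-c\cdot\nabla I(\hat u)$ is supported where $0\le\zeta_3-\zeta\le2\log^{-2}\tau$. Each of its terms contains a factor $\beta$, and $\beta\le\exp(-\frac12\log^2\tau)$ there. Derivatives of the phases in $X$ are $O(A)$. So $\pi=O(\tau^{-\infty})$ with all its derivatives. Since $\ip\pi{i\hat u}=0$, we can take $H:=\mathsf H(\pi,\hat u)$.

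For $\zeta\le\zeta_4$ we have $\sigma\approx1$, and the two estimates on $c$ are clear. For $\zeta\ge\zeta_4$ only $u_0$ and $U$ are present, and the difference of $c$ at $\tau+T$ and $\tau$ is $O(h)$ by Result \ref{Res:Corr}. There \eqref{Eqn:PhaseLead} gives
\[
-\partial_t\phi_\ell-(\partial_r\phi_\ell)^2\simeq\tfrac14A^2L^{-2}(y^2-v_\ell^2),
\]
so that $|c|\lesssim|1-\nu_1|+|1-\nu_2|+A^{-1}$. In this range $\mathsf f=\mathsf a=\sum_{\ell=1,2}\varrho_\ell y^2(1-\nu_\ell)^2$. Hence $|c|^2\lesssim f_0+h$.
\end{proof}

\Step6{The potential}
We extend $\Phi/N$, $\fd/N$, $c$, $J$ and $\log(|u|/\alpha)$ to a slightly larger interval $\zeta\in(-\delta_1,1+\delta_1)$. We use the operator of Seeley \cite{seeley}, which is linear, is bounded in every $C^s$ norm, and can be made to use only values near the endpoint concerned. We extend $H$ by zero and $f_0$ by constants. Near $\zeta=0$ we have $\sigma\approx1$. Near $\zeta=1$ we have $\sigma=h$ and $\Phi/N\in h\cS$. So for small $\delta_1$ the estimates of Results \ref{Res:Exact} and \ref{Res:Force} remain true.

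For $|z|\approx\alpha(\tau)$, with $u=u(X)$ and a large constant $B$, define
\begin{align*}
\Psi(X,z):={}&\frac\Phi N+\frac\fd N\log\frac{|z|}{|u|}+c\cdot\big(I(\hat z)-J\big)+B\,\big|I(\hat z)-J\big|^2\\
&+\tfrac12\ip{H\hat z}{\hat z}-\tfrac12\ip{H\hat u}{\hat u},\\
P(X,z):={}&N\Big(\frac{|z|}{|u|}\Big)^{2^*}\Psi(X,z).
\end{align*}
The function $P$ is gauge-invariant in $z$. Let $0\le\zeta\le1$ and $z=u(X)$. Then $P=\Phi$, and $\ip{\nabla_zP}u=2^*\Phi+\fd=\ip{\cL u}u$. By \eqref{Eqn:Force}, $\nabla_zP$ and $\cL u$ also have the same projection on the tangent space of the sphere. Thus
\begin{equation}\label{Eqn:Jet}
P(X,u(X))=\Phi(X),\qquad\nabla_zP(X,u(X))=\cL u(X).
\end{equation}

Since $|c|^2\lesssim\sigma$, we can fix $B$ so that $\Psi\approx\sigma+|I(\hat z)-J|^2$ for large $\tau$. In particular $h\lesssim\Psi\lesssim1$. Since $N|u|^{-2^*}=K\tau^\gamma(|u|/\alpha)^{-2^*}$, we get
\begin{equation}\label{Eqn:PSize}
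P\gtrsim\tau^{\gamma-1}|z|^{2^*},\qquad|\partial_X^{\nu}D_z^sP|\lesssim_{\nu,s}\tau^\gamma|z|^{2^*-s}.
\end{equation}
We also have
\begin{equation}\label{Eqn:PRad}
\ip z{\nabla_zP}=(2^*+o(1))P,\qquad P(\tau+T,\zeta,z)=(1+o(1))P(\tau,\zeta,z).
\end{equation}
The first relation holds because $\fd=o(N\sigma)$. For the second, replace $\tau$ by $\tau+T$. Then $N|u|^{-2^*}$ changes by a factor $1+O(h)$, $\Phi/N$ changes by $O(h^2)$, and the terms with $\fd$ or $H$ are $o(\sigma)$. By Result \ref{Res:Force}, the two remaining terms of $\Psi$ change by $o(\sigma+\sqrt\sigma\,|I(\hat z)-J|)=o(\Psi)$.

It remains to express $X$ in terms of $z$. Let $\mathcal C$ be the open cone where $z_{13}\ne0$ and $z_{14}/z_{13}=e^{\zeta+i\vartheta/M}$ with $-\delta_1<\zeta<1+\delta_1$. This defines $\zeta(z)$ and $\vartheta(z)\in\R/T\Z$, both constant along rays. For large $|z|$ define $\Lambda(z)$ by $\alpha(\Lambda(z))=|z|$, so that $\Lambda(z)\approx\log|z|$. Take a smooth $\varphi\ge0$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac34,\frac34)$, with $\sum_{l\in\Z}\varphi(\cdot-l)=1$. For large $z\in\mathcal C$ put
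\[
F_1(z):=\sum_{\tau\equiv\vartheta(z)\ (\mathrm{mod}\ T)}\varphi\Big(\frac{\Lambda(z)-\tau}T\Big)\,P(\tau,\zeta(z),z).
\]
By \eqref{Eqn:Period}, near $z=u(X)$ there is a single term, and its weight is $1$. So \eqref{Eqn:Jet} and Lemma \ref{Lem:Env} give $F_1(u)=\Phi$ and $\nabla F_1(u)=\cL u$. Since $\sum_l\varphi'(\cdot-l)=0$, \eqref{Eqn:PRad} gives $\ip z{\nabla F_1}=(2^*+o(1))F_1$ as $|z|\to\infty$.

The vectors $\hat u(X)$ with $0\le\zeta\le1$ lie in a compact subset of $\mathcal C$, because $|\hat u^{13}|\gtrsim\Omega^{-1}$. Take a smooth gauge-invariant function $\chi_2$ on the sphere with values in $[0,1]$, supported in $\mathcal C$ and equal to $1$ near this set. For large $|z|$ put
\[
F_2(z):=\chi_2(\hat z)F_1(z)+(1-\chi_2(\hat z))\,|z|^{2^*}\log^\gamma|z| .
\]
By \eqref{Eqn:PSize}, $F_2$ satisfies \eqref{Eqn:Growth} for large $|z|$. So for $|z|\ge R_1$, with $R_1$ large,
\[
F_2\ge|z|^{2^*},\qquad\ip z{\nabla F_2}\ge(2^*-\tfrac\varepsilon2)F_2 .
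\]
The smooth function $F_3(z):=|z|^6(1+|z|^2)^{\frac{2^*}2-3}$ satisfies $F_3\le|z|^{2^*}$ and $\ip z{\nabla F_3}\ge2^*F_3$. Let $\chi_3(|z|)$ increase from $0$ at $R_1$ to $1$ at $2R_1$. Then
\[
F:=\chi_3F_2+(1-\chi_3)F_3
\]
is $\frac\varepsilon2$-defocusing and satisfies \eqref{Eqn:Growth}, and $\cL u=\nabla F(u)$ for all large $\tau$.

\Step7{Conclusion}
The set where $\tau$ is large contains a punctured rectangle as in Proposition \ref{Prop:Local}. We have $|u|\approx\alpha(\tau)$, which tends to infinity at the origin. At time $t$ the largest value of $\tau$ is $\tau_*(t)$, and $e^{2\tau_*}\approx|t|^{-1}\log^{-1/2}\frac1{|t|}$. Since $1+\kappa=\frac12(n-2)(\gamma-1)$, this gives the first part of (i). On the shell $\frac12\le\zeta\le\frac34$ we have $u_0=\sqrt{\rho_1}$ and $|\partial_r^2u_0|\approx\alpha e^{2\tau}$. So $\|D^2u(t)\|_{L^2}\gtrsim e^{\tau_*}\tau_*^{-(1+\kappa)/2}$, which gives the second part.

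By \eqref{Eqn:Param}, the integrals of $|u|^2$ and of $|\nabla u|^2+2F(u)$ over the ball of radius $r$ are constant multiples of $Z(t,r)$ and $E(t,r)$. Both tend to zero at the origin. Since $u$ is smooth elsewhere, $u(t)\to u(0)$ in $H^1$ of the ball. The set where $\tau\in[l,l+1]$ has measure $O(e^{-(n+2)l})$, so it contributes $O\big(l^{-(1+\kappa)\frac{n+2}{n-2}}\big)$ to the integral of $|u|^{\frac{2(n+2)}{n-2}}$. This is summable, and (a) is proved.

At $t=0$ we have $|u|^2=r^{1-n}\partial_r(2r^2\lambda^{-1-\kappa})$ with $\lambda=\log\frac1r$. This is strictly decreasing for small $r$, which is (b). For $\zeta\ge\frac12$ seven components of $u$ are $\sqrt{\rho_2}\,(w_\flat+\xi)$, so $u$ is free. Finally $u^{13}\ne0$ and $u^{14}/u^{13}=e^{\zeta+i\tau/M}$. On the segment in (c), $\tau=\log\frac1r$ ranges over an interval of length $\log9<T$. This proves (c). \qed

\subsection{Proof of Lemma \ref{Lem:Prof}}\label{Subsec:Prof}

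A positive function $\nu_\ell$ determines $\mathsf z_\ell$ through $y\mathsf z_\ell'=2\mathsf z_\ell/\nu_\ell$ and $\mathsf z_\ell(1)=1$, and then $\varrho_\ell=y^{1-n}\mathsf z_\ell'$. If $\nu_\ell=1$ for $y\ge1$ and $\nu_\ell=\frac2n$ near $0$, then $\varrho_\ell$ is constant near $0$ and \eqref{Eqn:Cont} holds. Let
\[
\mathfrak r(\nu):=\frac{(\nu-1)((n-1)\nu-1)}\nu .
\]
With sums over $\ell=1,2$, put
\begin{align*}
R&:=\sum\varrho_\ell(v_\ell-y)((n-1)v_\ell-y)=2y^{2-n}\sum\mathsf z_\ell\,\mathfrak r(\nu_\ell),\\
S&:=\sum\varrho_\ell v_\ell(y-v_\ell)=2y^{2-n}\sum\mathsf z_\ell(1-\nu_\ell).
\end{align*}
Then
\begin{equation}\label{Eqn:RS}
R+(n-2)S=\sum\varrho_\ell(v_\ell-y)^2 .
\end{equation}
We first choose $\nu_1,\nu_2$ and $y_1$ so that
\begin{equation}\label{Eqn:Goal}
R=0\ \text{ for }y\ge y_1,\qquad\mathsf g(y):=S(y)+\int_y^1R(s)\,\frac{ds}s>0\ \text{ for }0\le y<1 .
\end{equation}
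We work from $y=1$ inwards.

\begin{itemize}
\item \emph{Near $y=1$.} Let $\nu_1:=1-\exp(-\frac1{1-y})$ for $y<1$ and $\nu_1:=1$ for $y\ge1$. Since $\mathfrak r(1)=0$ and $\mathfrak r'(1)=n-2\ne0$, the condition $R=0$ determines $\nu_2$ near $1$ as a smooth function of $y$ and $\mathsf z_2$. Solving the resulting differential equation for $\mathsf z_2$ gives $\nu_2$ near $y=1$, with $\nu_2=1$ for $y\ge1$. Choose $y_1<1$ so that both $\nu_\ell$ are defined, and larger than $\frac1n$, near $[y_1,1]$. By \eqref{Eqn:RS}, $\mathsf g=S>0$ on $[y_1,1)$. Let $s_1:=S(y_1)$.

\item \emph{A thin layer.} On $[y_1-\delta,y_1]$ use a cutoff to replace $\nu_\ell$ by a convex combination of $\nu_\ell$ and $\frac1n$, equal to $\nu_\ell$ at the right end and to $\frac1n$ at the left end. This only lowers $\nu_\ell$, and $\mathsf z_\ell=\mathsf z_\ell(y_1)+O(\delta)$. So $S\ge s_1-O(\delta)$ and $R=O(1)$ in the layer. Thus $\mathsf g>0$ there for small $\delta$.

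\item \emph{The interior.} For $y\le y_1-\delta$ take $\nu_\ell=\frac1n$. Then $\mathsf z_\ell$ is a multiple of $y^{2n}$. Since $\mathfrak r(\frac1n)=1-\frac1n$, we have $R=S$, and this is a positive multiple of $y^{n+2}$. Hence
\[
\mathsf g(y)\ge\frac{S(y_1-\delta)}{n+2}-O(\delta)\ge\frac{s_1}{2(n+2)}
\]
for small $\delta$, which we now fix.

\item \emph{The centre.} On $[\delta',2\delta']$ let $\nu_\ell$ pass monotonically from $\frac2n$ to $\frac1n$, and take $\nu_\ell=\frac2n$ on $[0,\delta']$. On $[0,2\delta']$ we have $|R|+|S|\lesssim(\delta')^ny^2$. So $\mathsf g$ changes by $O((\delta')^{n+2})$ and stays positive for small $\delta'$.
\end{itemize}
This proves \eqref{Eqn:Goal}.

Now we split the first fluid into three. Suppose that $|\mathsf q|<\mu\mathsf m$. Solving \eqref{Eqn:Vel} we find, with sums over $\ell\in\{0,+,-\}$, that $\sum\varrho_\ell=\varrho_1$, $\sum\varrho_\ell v_\ell=\varrho_1v_1$ and
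\[
\sum\varrho_\ell v_\ell^2=\varrho_1v_1^2+\mathcal V,\qquad\mathcal V:=\frac{y^2\big(\frac2n\mathsf p-\mathsf q\nu_1\big)^2}{\mu^2\mathsf m-\mathsf q^2/\varrho_1}.
\]
So the identity in \eqref{Eqn:Prof} is the equation
\begin{equation}\label{Eqn:ODE}
-\tfrac1ny\mathsf p'=R+(n-1)\mathcal V .
\end{equation}
When it holds, \eqref{Eqn:Hom} gives $\mathsf f=(n-2)(\frac1n\mathsf p+S-\mathcal V)$.

Fix $y_2\in(y_1,y_3)$ and let $x:=y^2\in[0,y_2^2]$. On this interval $\mathsf m$ is bounded below and $R/x$ is smooth. After division by $x$, \eqref{Eqn:ODE} reads
\[
-\tfrac2n\mathsf p_x=R/x+\mu^{-2}\,\mathcal W(x,\mathsf p,\mathsf p_x,\mu^{-2}),
\]
where $\mathcal W$ is smooth for bounded $(\mathsf p,\mathsf p_x)$ and large $\mu$, and vanishes when $\mathsf p=\mathsf p_x=0$. For large $\mu$ the implicit function theorem turns this into a regular differential equation for $\mathsf p$, depending smoothly on $\mu^{-2}$. Take the solution with $\mathsf p=0$ at $y=y_1$. It vanishes on $[y_1,y_2]$ by uniqueness, and we extend it by zero.

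As $\mu\to\infty$, $\mathsf p$ converges in $C^1$ to $n\int_y^1R(s)\frac{ds}s$. Hence $|\mathsf q|<\mu\mathsf m$ on $[0,y_3)$ for large $\mu$, and $\mathsf f\to(n-2)\mathsf g$ uniformly on $[0,y_1]$. For $y\ge y_1$ we have $\mathsf f=(n-2)\mathsf g$ exactly. So \eqref{Eqn:Goal} gives $\mathsf f>0$ on $[0,1)$. \qed

\end{document}
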